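\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{corollary}{\sc Corollary}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Fin}{\hfill$\Box$\medskip}
\newcommand{\Proof}{\noindent\textsc{Proof:} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}

\title{\textbf{Uniform observability, control and stabilization of the wave equation on unstructured meshes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which control properties of the wave equation survive discretization when the mesh has no structure. We consider the standard upwind discontinuous Galerkin scheme, of any degree, in any dimension, on an arbitrary quasi-uniform simplicial mesh. We prove that, with boundary or interior damping, the scheme is exponentially stable uniformly in the mesh if and only if the continuous problem is exponentially stable. We also prove a uniform boundary observability inequality in the energy norm. It holds whenever the continuous one does, in the same time, and its only additional term is the energy dissipated by the scheme. No filtering is used. This yields discrete controls that converge strongly for all admissible data. The proofs rest on a smoothing property of upwind schemes on general meshes. In the opposite direction, we give explicit quasi-uniform meshes on which the classical remedies for conforming finite elements fail: Fourier filtering at the scale $1/h$, the two-grid method, and Tychonoff regularization or viscosity of size $h^2$. The exact filtering threshold for these elements is $h^{-2/3}$.
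\end{abstract}

\noindent
\textbf{Mathematics Subject Classification (2020)-} 35L05, 65M60, 93B05, 93B07, 93D23.

\section{Introduction. The uniform controllability problem}

Let $\Omega\subset\R^d$, $d\ge1$, be a bounded connected open set with smooth boundary $\Gamma$ and outward normal $\nu$. We set $Q_T=\Omega\times(0,T)$ and $\Sigma_T=\Gamma\times(0,T)$ and consider the controlled system
\begin{equation}\label{wave}
\left\{\begin{array}{ll}
y_{tt}-\nabla\cdot(a(x)\nabla y)=0 & \text{in } Q_T\\
y=\rho\,v & \text{on } \Sigma_T\\
(y,y_t)(\cdot,0)=(y_0,y_1) & \text{in } \Omega.
\end{array}\right.
\end{equation}
The matrix $a$ is symmetric, positive definite and smooth in $\overline\Omega$. The function $\rho(x,t)=\chi(x)\eta(t)$, with $\chi\in C^\infty(\Gamma)$ and $\eta\in C_c^\infty(0,T)$, localizes the control $v\in L^2(\Sigma_T)$. For $(y_0,y_1)\in L^2(\Omega)\times H^{-1}(\Omega)$, there is a unique solution in $C^0([0,T];L^2(\Omega))\cap C^1([0,T];H^{-1}(\Omega))$, see~\cite{Lions}. We call $v$ a \emph{null control} if $y(\cdot,T)=y_t(\cdot,T)=0$.

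Null controls exist for all data if and only if the finite energy solutions $\phi$ of the homogeneous Dirichlet problem satisfy the \emph{observability inequality}
\begin{equation}\label{obs}
\|\nabla\phi(\cdot,0)\|_{L^2}^2+\|\phi_t(\cdot,0)\|_{L^2}^2\le C\iint_{\Sigma_T}\rho^2\,|a\nabla\phi\cdot\nu|^2 .
\end{equation}
By~\cite{BLR}, this is the case if $\{\chi\neq0\}$ satisfies the geometric control condition in a time $T^\star$ and $\eta\ne0$ on an interval of length greater than $T^\star$. Any $T>T^\star$ can thus be used.

It has been known since~\cite{GLL,BIW} that standard discretizations destroy this property, and also the exponential decay produced by damping. Spurious waves of frequency about $1/h$ do not propagate, so the discrete constants degenerate with the mesh size $h$. On uniform grids the phenomenon is well understood and there are several remedies: filtering the frequencies above $\varepsilon/h$~\cite{IZ}, Tychonoff regularization~\cite{GLL}, the two-grid method~\cite{Glo,IgZ}, numerical viscosity of size $h^2$~\cite{TZ} and mixed elements~\cite{CM}. We refer to the surveys~\cite{Z05,EZ12} and, for high order schemes, to~\cite{LW}.

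What happens on irregular meshes is one of the main problems left open in these surveys. In one dimension, there are positive results for mixed elements~\cite{E10} and for suitably graded meshes~\cite{EMZ}. For general finite element meshes and distributed observation, Ervedoza~\cite{E09} obtained uniform estimates for frequencies below $\varepsilon h^{-1/2}$, and deduced uniform stabilization with a viscosity much larger than $h^2$. Miller~\cite{Miller} raised the threshold to $\varepsilon h^{-2/3}$. As far as we know, it was not known whether the scale $\varepsilon/h$ can be reached, nor whether any scheme is uniformly observable or stabilizable from the boundary on unstructured meshes when $d\ge2$.

A second line of work avoids the discrete inequality. C\^{\i}ndea, Fern\'andez-Cara and M\"unch~\cite{CFM} use $C^1$ space-time elements in one dimension, so that the continuous estimate applies directly to discrete functions. They leave open the uniform stability of formulations with less regular elements. Convergent methods on general meshes, with rates for smooth data, are given in~\cite{CMT,BFO,BFMO}. These works approximate a control of~\eqref{wave}; they do not provide a discrete evolution that is uniformly observable in the energy norm.

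In this paper we solve the problem for quasi-uniform meshes, with a scheme that is already in common use. Let $U(t)$ be a solution of the upwind discontinuous Galerkin scheme of degree $p\ge0$ for the first order form of the wave equation, with no stationary component. Our results are the following.
\begin{enumerate}
\item With interior or boundary damping, $\|U(t)\|\le Me^{-\mu t}\|U(0)\|$ with constants independent of the mesh if and only if the continuous problem is exponentially stable (Theorem~\ref{th:stab}). This gives approximations of the kind sought in~\cite{BIW}, for any geometry and any order.
\item Without damping, \eqref{obs} implies, for the same $T$ and $\rho$,
$$
\|U(0)\|^2\le C\Bigl(\iint_{\Sigma_T}\rho^2|q\cdot\nu|^2+\|U(0)\|^2-\|U(T)\|^2\Bigr),
$$
where $q$ is the discrete counterpart of $a\nabla\phi$ (Theorem~\ref{th:obs}). A discrete wave is therefore either observed or dissipated by the scheme itself.
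\item The discrete system is uniformly null controllable by the boundary control and a correction of the numerical fluxes. For all data, the correction tends to zero and the boundary control converges strongly to the control of minimal norm (Theorem~\ref{th:control}).
\item Conforming elements behave very differently. The threshold $h^{-2/3}$ is optimal, and the filtering, two-grid, Tychonoff and viscosity remedies, at the scales used on uniform grids, fail on meshes with just two cell lengths (Theorem~\ref{th:trap} and Corollary~\ref{cor:fail}).
\end{enumerate}

The positive results come from the coincidence of two thresholds. Put
\begin{equation}\label{kh}
k_h:=h^{-\frac{2p+1}{2p+2}},\qquad\text{so that}\qquad h^{p+1/2}\,k_h^{p+1}=1 .
\end{equation}
Below the frequency $k_h$, the scheme agrees with the wave equation up to its own dissipation. This is a duality argument, in the spirit of~\cite{JP,CLSS} and, in control problems, of~\cite{BFO,BFMO}. Above $k_h$, we show that the scheme damps every wave, whatever the mesh. On uniform grids this can be read from the dispersion relation~\cite{Ains}; here it follows from the fact that $p+1$ differentiations annihilate the discrete functions inside each element.

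Section~\ref{s:scheme} describes the scheme and Section~\ref{s:smooth} establishes the smoothing property. Stabilization and observability are treated in Section~\ref{s:main}, and the discrete controls in Section~\ref{s:control}. Section~\ref{s:trap} is devoted to conforming elements and Section~\ref{s:end} to further comments. The Appendix contains the proof of a regularity result for the continuous controls.

\section{The first order system and its upwind approximation}\label{s:scheme}

\subsection{The continuous problem}

We allow damping from the start. Let $\Gamma=\Gamma_D\cup\Gamma_R$ be a partition into unions of connected components. Let $b\in C^\infty(\overline\Omega)$ and $\theta\in C^\infty(\Gamma)$ satisfy $b\ge0$, $\theta=1$ on $\Gamma_D$ and $0\le\theta<1$ on $\Gamma_R$. On a hypersurface with unit normal $n$, we write $\zeta=(n\cdot an)^{1/2}$.

The state space is $H=L^2(\Omega)\times L^2(\Omega)^d$. For $U=(y,q)$ and $V=(z,r)$, we set
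$$
(U,V)=\int_\Omega (yz+a^{-1}q\cdot r),\qquad LU=(-\nabla\cdot q+by,\,-a\nabla y),\qquad L^*V=(\nabla\cdot r+bz,\,a\nabla z),
$$
and we denote by $\|\cdot\|$ the norm of $H$. The system is
\begin{equation}\label{sys}
U_t+LU=0\ \text{ in }\Omega,\qquad \theta\zeta y+(1-\theta)\,q\cdot\nu=0\ \text{ on }\Gamma .
\end{equation}
For $U=(\phi_t,a\nabla\phi)$, this is the equation $\phi_{tt}-\nabla\cdot(a\nabla\phi)+b\phi_t=0$ with a Dirichlet condition on $\Gamma_D$ and a dissipative Neumann condition on $\Gamma_R$.

The elements of
$$
\NN=\{(0,q)\in H:\ \nabla\cdot q=0,\ \ q\cdot\nu=0\text{ on }\Gamma_R\}
$$
are stationary and play no role in the wave equation. The usual energy space is
$$
X=\NN^\perp=\{(y,a\nabla\phi):\ y\in L^2(\Omega),\ \phi\in H^1(\Omega),\ \phi=0\text{ on }\Gamma_D\}.
$$
Let $P$ be the orthogonal projector onto $X$ and $A$ the realization of $L$ in $X$ with the boundary condition~\eqref{sys}. Then $e^{-tA}$ is a contraction semigroup, and $A^*$ is conjugate to $A$ by the reflection $(y,q)\mapsto(y,-q)$. By elliptic regularity, for every integer $s\ge1$,
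\begin{equation}\label{ell}
\|Z\|_{H^s}\le C\|(1+A)^sZ\|\quad\forall Z\in D(A^s),
\end{equation}
and the same is true of $A^*$.

We speak of the \emph{conservative case} when $\Gamma_R=\emptyset$ and $b=0$. Then $A^*=-A$. We identify the data of~\eqref{wave} with $Y_0=(y_0,a\nabla\psi_0)\in X$, where $\psi_0\in H^1_0(\Omega)$ and $\nabla\cdot(a\nabla\psi_0)=y_1$. The next result is essentially contained in~\cite{EZ10}; see also~\cite{DL}. It is proved in the Appendix.

\begin{proposition}\label{p:reg}
In the conservative case, assume~\eqref{obs}. For $Y_0\in X$, the null control of minimal norm is $v=\rho\,r\cdot\nu$, where $\Phi=(z,r)=e^{-tA}\Phi_0$ for some $\Phi_0\in X$, and $\|v\|_{L^2(\Sigma_T)}\le C\|Y_0\|$. If $Y_0\in D(A^s)$ with $s\ge1$ an integer, there is $Y=(y,q)\in C^1([0,T];H)\cap C^0([0,T];H^s)$ such that
$$
Y_t+LY=0,\quad y=\rho v\ \text{ on }\Sigma_T,\quad Y(0)=Y_0,\quad Y(T)\in\NN,
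$$
and $\max_t\bigl(\|Y(t)\|_{H^s}+\|\Phi(t)\|_{H^s}\bigr)\le C\|(1+A)^sY_0\|$.
\end{proposition}

\subsection{The finite dimensional spaces $V_h$}

Fix an integer $p\ge0$ and a number $\kappa>0$. A \emph{mesh} of size $h\le1$ is a conforming partition of $\Omega$ into elements $K=F_K(\hat K)$ with the following properties:
\begin{itemize}
\item $\hat K$ is a simplex of diameter at most $h$ that contains a ball of radius $\kappa h$;
\item $F_K$ is an orientation preserving diffeomorphism, and $F_K^{\pm1}$ are bounded by $1/\kappa$ in $C^{p+2}$;
\item the two parametrizations of an interior face differ by an affine map.
\end{itemize}
The maps $F_K$ serve to fit the boundary~\cite{Ber} and can be the identity away from it. Nothing is assumed about the arrangement of the elements. \emph{Throughout, constants may depend on $p$, $\kappa$ and the continuous problem, but not on the mesh.}

Let $V_h\subset H$ be the space of the $U=(y,q)$ such that, on each element, the components of
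$$
\hat U=\bigl(y\circ F_K,\ \det(DF_K)\,DF_K^{-1}\,(q\circ F_K)\bigr)
$$
are polynomials of degree at most $p$. No continuity is imposed. Let $\Pi$ be the orthogonal projector onto $V_h$, which acts element by element. We set
$$
\NN_h=\NN\cap V_h,\qquad X_h=V_h\cap\NN_h^\perp .
$$
With $\|\cdot\|_\partial$ the $L^2$ norm on the boundaries of all the elements, we have the usual inequalities
\begin{equation}\label{approx}
h^{1/2}\|U\|_\partial\le C\|U\|\quad (U\in V_h),\qquad
\|Z-\Pi Z\|+h^{1/2}\|Z-\Pi Z\|_\partial\le Ch^s\|Z\|_{H^s}\quad(1\le s\le p+1).
\end{equation}

In the proofs we also use the $H(\mathrm{div})$-conforming Raviart--Thomas space $W_h$ of order $p$, with zero normal trace on $\Gamma_R$, and its canonical interpolant $I$, see~\cite{BBF}. Let $r\in H^s$ with $1\le s\le p+1$ and $r\cdot\nu=0$ on $\Gamma_R$. Then $Ir\in W_h$ and $\|r-Ir\|_{L^2}\le Ch^s\|r\|_{H^s}$. Moreover, $\nabla\cdot Ir=\nabla\cdot r$ if $\nabla\cdot r\in\nabla\cdot W_h$. Finally, if $w\in W_h$ is divergence free, then $(0,w)\in\NN_h$. In particular,
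\begin{equation}\label{kernel}
\dist(Z,\NN_h)\le Ch^s\|Z\|_{H^s}\qquad\forall Z\in\NN\cap H^s .
\end{equation}

\subsection{The scheme}

On an interior face $F$ with normal $n$ pointing from the side $-$ to the side $+$, let $[y]=y^--y^+$ and $[q]=(q^--q^+)\cdot n$, and let $\{\cdot\}$ denote the average. For piecewise $H^1$ functions $U=(y,q)$ and $V=(z,r)$, set
\begin{align*}
c_h(U,V)&=-\sum_K\int_K(z\,\nabla\cdot q+r\cdot\nabla y)+\sum_F\int_F\bigl([q]\{z\}+[y]\{r\cdot n\}\bigr)+\int_\Gamma\bigl(\theta\,y\,r\cdot\nu+(1-\theta)\,z\,q\cdot\nu\bigr),\\
s_h(U,V)&=\sum_F\int_F\Bigl(\frac\zeta2[y][z]+\frac1{2\zeta}[q][r]\Bigr)+\int_\Gamma\Bigl(\theta\zeta\,yz+\frac{1-\theta}{\zeta}(q\cdot\nu)(r\cdot\nu)\Bigr)+\int_\Omega b\,yz,
\end{align*}
and $|U|_h=s_h(U,U)^{1/2}$. The form $c_h$ is skew-symmetric. We define operators on $V_h$ by $(C_hU,V)=c_h(U,V)$ and $(A_hU,V)=c_h(U,V)+s_h(U,V)$. The \emph{upwind scheme} is
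\begin{equation}\label{scheme}
U'+A_hU=0 .
\end{equation}
This is the discontinuous Galerkin method with the Godunov flux. Its solutions satisfy
\begin{equation}\label{energy}
\|U(t)\|^2+2\int_0^t|U|_h^2=\|U(0)\|^2 .
\end{equation}
As in the continuous case, $A_h^*$ is conjugate to $A_h$ by $(y,q)\mapsto(y,-q)$. The operators $A_h$, $A_h^*$ and $C_h$ vanish on $\NN_h$, so they leave $X_h$ invariant.

Let $L_0$ be the principal part of $L$, applied element by element. In the variables $\hat U$, it reads
\begin{equation}\label{Lhat}
\widehat{L_0U}=-M_K(\hat x)\,(\hat\nabla\cdot\hat q,\ \hat\nabla\hat y),
\end{equation}
where the matrices $M_K$ are uniformly bounded in $C^{p+1}$. We split
\begin{equation}\label{split}
A_h=N+R,\qquad N=\Pi L_0,\qquad \|N\|\le Ch^{-1},\qquad \|RU\|\le Ch^{-1/2}|U|_h .
\end{equation}
The last bound follows from~\eqref{approx}, because all the remaining terms of $c_h+s_h$ contain a factor controlled by $|U|_h$. In particular $\|A_h\|\le C/h$.

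\begin{lemma}\label{l:cons}
Let $U\in V_h$, $Z=(z,r)\in H^s$ with $1\le s\le p+1$, and $E=Z-\Pi Z$. Then
\begin{equation}\label{cons1}
|E|_h\le Ch^{s-1/2}\|Z\|_{H^s},\qquad |c_h(U,E)|\le Ch^{s-1/2}\bigl(|U|_h+h^{1/2}\|U\|\bigr)\|Z\|_{H^s}.
\end{equation}
If, in addition, $Z\in D(A^*)$, then
\begin{equation}\label{cons2}
|(U,A^*Z)-(A_hU,Z)|\le Ch^{s-1/2}\bigl(|U|_h+h^{1/2}\|U\|\bigr)\|Z\|_{H^s}.
\end{equation}
In the conservative case, without any boundary condition on $Z$,
\begin{equation}\label{cons3}
c_h(U,Z)=(U,L^*Z)-\int_\Gamma z\,q\cdot\nu .
\end{equation}
\end{lemma}

\Proof The bounds on $|E|_h$ and on the face terms of $c_h(U,E)$ come from~\eqref{approx}. The volume term is $(L_0U,E)=((1-\Pi)L_0U,E)$. If we freeze $M_K$ at a point in~\eqref{Lhat}, we get an element of $V_h$, with an error at most $Ch\|\hat\nabla\hat U\|_{L^2(\hat K)}\le C\|\hat U\|_{L^2(\hat K)}$. Hence $\|(1-\Pi)L_0U\|\le C\|U\|$, and \eqref{cons1} follows.

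Since $Z$ has no jumps, integration by parts on each element gives
$$
c_h(U,Z)+s_h(U,Z)=(U,L^*Z)+\int_\Gamma\bigl(y-\zeta^{-1}q\cdot\nu\bigr)\bigl(\theta\zeta z-(1-\theta)\,r\cdot\nu\bigr).
$$
This contains~\eqref{cons3}. If $Z\in D(A^*)$, the boundary integral vanishes. As $(A_hU,Z)=(A_hU,\Pi Z)$, we then have $(U,A^*Z)-(A_hU,Z)=c_h(U,E)+s_h(U,E)$, whence~\eqref{cons2}. \Fin

\section{A smoothing property of the upwind scheme}\label{s:smooth}

The operator $A_h$ has norm of order $1/h$. The following estimate says that, at any positive time, only frequencies of order $k_h$ or less are left.

\begin{proposition}\label{p:smooth}
For every mesh and every $t>0$,
$$
\|A_he^{-tA_h}\|\le C\,\min(t,1)^{-\frac1{2p+2}}\;k_h .
$$
\end{proposition}

\Proof We first claim that
\begin{equation}\label{nilp}
\|N^{p+1}\|\le Ch^{-p}.
\end{equation}
For constant $a$ and straight elements, $N$ lowers the degree and $N^{p+1}=0$. In general, $\Pi$ is a weighted $L^2(\hat K)$ projection onto polynomials of degree $p$. By the Bramble--Hilbert lemma and inverse inequalities, it is uniformly bounded in $H^j(\hat K)$ for $j\le p$. Hence~\eqref{Lhat} gives $\|\widehat{NU}\|_{H^j(\hat K)}\le C\|\hat U\|_{H^{j+1}(\hat K)}$ for $0\le j\le p$. The derivatives of $\hat U$ of order $p+1$ vanish, so
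$$
\|\widehat{N^{p+1}U}\|_{L^2(\hat K)}\le C\|\hat U\|_{H^{p+1}(\hat K)}=C\|\hat U\|_{H^{p}(\hat K)}\le Ch^{-p}\|\hat U\|_{L^2(\hat K)},
$$
which is~\eqref{nilp}.

Now let $U(t)=e^{-tA_h}U_0$ with $\|U_0\|=1$. From the identity
$$
A_h^{p+1}=N^{p+1}+\sum_{i=0}^pN^{p-i}R\,A_h^{i}
$$
and \eqref{split}--\eqref{nilp}, we get
$$
\|A_h^{p+1}U(t)\|\le Ch^{-p}+Ch^{-p-1/2}\sum_{i=0}^p\bigl|(hA_h)^iU(t)\bigr|_h .
$$
Each $(hA_h)^iU$ is a solution of~\eqref{scheme} with bounded initial data. By~\eqref{energy}, the terms of the sum are therefore bounded in $L^2(0,\infty)$, and
$$
\int_0^1\|A_h^{p+1}U(t)\|^2\,dt\le Ch^{-2p-1}.
$$
The integrand is nonincreasing, so $\|A_h^{p+1}U(t)\|\le C\min(t,1)^{-1/2}k_h^{p+1}$.

The generator of a contraction semigroup satisfies $\|A_hV\|^2\le4\|V\|\,\|A_h^2V\|$, see~\cite{KR}. By induction, $\|A_hV\|^{p+1}\le C_p\|V\|^p\|A_h^{p+1}V\|$. Taking $V=U(t)$ ends the proof. \Fin

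We must translate this into a statement about the continuous operator. First, discrete states are close to the energy space. This is a discrete involution property of the type studied in~\cite{EG}, and the argument is the classical one for discrete compactness.

\begin{lemma}\label{l:inv}
For all $U\in X_h$, one has $\|U-PU\|\le C\bigl(h\|A_hU\|+h^{1/2}|U|_h\bigr)$.
\end{lemma}

\Proof Let $U=(y,q)$. Average the normal moments of $q$ on the interior faces, set them to zero on $\Gamma_R$ and keep the other degrees of freedom. This gives $w\in W_h$ with
$$
\|q-w\|_{L^2}\le Ch^{1/2}|U|_h .
$$
Testing $NU$ with $(z,0)$, where $\hat z=\hat\nabla\cdot\hat q$, we see that the elementwise divergence of $q$ is bounded in $L^2$ by $C\|NU\|$. By~\eqref{split} and an inverse inequality,
$$
\|\nabla\cdot w\|_{L^2}\le C\bigl(\|A_hU\|+h^{-1/2}|U|_h\bigr).
$$
Let $\phi$ solve $\nabla\cdot(a\nabla\phi)=\nabla\cdot w$, with $\phi=0$ on $\Gamma_D$ and $a\nabla\phi\cdot\nu=0$ on $\Gamma_R$. (If $\Gamma_D=\emptyset$, the compatibility condition is satisfied.) Then $\|a\nabla\phi\|_{H^1}\le C\|\nabla\cdot w\|_{L^2}$, and $(0,w-I(a\nabla\phi))\in\NN_h$. The function $(0,q-a\nabla\phi)$ is orthogonal to $\NN_h$, and
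$$
q-a\nabla\phi=\bigl(w-I(a\nabla\phi)\bigr)+(q-w)+(I-1)(a\nabla\phi).
$$
Its norm is thus at most $C\|q-w\|_{L^2}+Ch\|\nabla\cdot w\|_{L^2}$. Since $(y,a\nabla\phi)\in X$, the result follows. \Fin

For $k\ge1$, we introduce the regularizing operator
$$
S_k=(1+A/k)^{-p-1}P .
$$
It is a contraction on $H$, its adjoint is $(1+A^*/k)^{-p-1}P$, and
\begin{equation}\label{Sk}
\|(1+A)^{p+1}S_k\|+\|(1+A^*)^{p+1}S_k^*\|\le Ck^{p+1}.
\end{equation}
This operator is only a tool in the proofs.

\begin{proposition}\label{p:low}
Let $T>0$, $\Lambda\ge1$ and $k=\Lambda k_h$. There is $C$, independent of $\Lambda$, such that, for all $V\in X_h$,
$$
\|(1-S_k)e^{-TA_h}V\|+\|(1-S_k^*)e^{-TA_h^*}V\|\le C\bigl(\Lambda^{-1}+h^{\frac1{4p+4}}\bigr)\|V\| .
$$
\end{proposition}

\Proof By reflection, it suffices to bound the first term. Let $\|V\|=1$, $U=e^{-TA_h}V$ and $\epsilon=(hk_h)^{1/2}=h^{1/(4p+4)}$. Proposition~\ref{p:smooth} gives $\|A_hU\|\le Ck_h$, and so $|U|_h^2=(A_hU,U)\le Ck_h$. By Lemma~\ref{l:inv}, $\|U-PU\|\le C\epsilon$.

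Let $G=(1+A/k)^{-1}$, let $W\in X$ with $\|W\|=1$ and put $Z=G^*W$. Then $\|Z\|\le1$ and, by~\eqref{ell}, $\|Z\|_{H^1}\le Ck$. Using~\eqref{cons2} with $s=1$, we find
$$
|((1-G)PU,W)|=k^{-1}|(U,A^*Z)|\le k^{-1}\|A_hU\|+C\bigl(h^{1/2}|U|_h+h\bigr)\le C(\Lambda^{-1}+\epsilon).
$$
Finally, $\|(1-G^{p+1})PU\|\le(p+1)\|(1-G)PU\|$, because $G$ is a contraction. \Fin

\section{Uniform stabilization and uniform observability}\label{s:main}

\subsection{The damped system}

\begin{theorem}\label{th:stab}
The following assertions are equivalent:
\begin{enumerate}
\item[(i)] The semigroup $e^{-tA}$ is exponentially stable in $X$.
\item[(ii)] There exist $h_0,M,\mu>0$ such that, for every mesh of size $h\le h_0$,
$$
\|e^{-tA_h}U_0\|\le Me^{-\mu t}\|U_0\|\qquad\forall t\ge0,\quad\forall U_0\in X_h .
$$
\end{enumerate}
\end{theorem}

\Proof Let $U(t)=e^{-tA_h}U_0$ and $Z(t)=e^{-(T-t)A^*}Z_T$, with $Z_T\in D((A^*)^{p+1})$. Then $\frac{d}{dt}(U,Z)=(U,A^*Z)-(A_hU,Z)$. By~\eqref{ell} and~\eqref{cons2} with $s=p+1$,
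\begin{equation}\label{dual1}
|(U(T),Z_T)-(U_0,Z(0))|\le C_T\,h^{p+1/2}\bigl(D+h^{1/2}\|U_0\|\bigr)\|(1+A^*)^{p+1}Z_T\|,
\end{equation}
where $D^2=\int_0^T|U|_h^2=\frac12(\|U_0\|^2-\|U(T)\|^2)$.

Assume (i) and fix $T$ such that $\|e^{-TA}\|\le1/4$. Let $U_0\in X_h$ with $\|U_0\|=1$ and let $k=\Lambda k_h$. Take $Z_T=S_k^*W$ in~\eqref{dual1}, with $W$ an arbitrary unit vector. In view of~\eqref{Sk} and~\eqref{kh},
$$
\|S_kU(T)\|\le\tfrac14+C\Lambda^{p+1}(D+h^{1/2}).
$$
Adding the estimate in Proposition~\ref{p:low}, we obtain
$$
\|U(T)\|\le\tfrac14+C\Lambda^{p+1}(D+h^{1/2})+C\bigl(\Lambda^{-1}+h^{\frac1{4p+4}}\bigr).
$$
We choose first $\Lambda$ large and then $h_0$ small, so that $\|U(T)\|\le\frac12+C_1D$ for $h\le h_0$. If $D\le1/(4C_1)$, then $\|U(T)\|\le3/4$. Otherwise, $\|U(T)\|^2=1-2D^2\le1-1/(8C_1^2)$. Thus the norm of $e^{-TA_h}$ on $X_h$ is bounded by a fixed number less than $1$, and (ii) follows.

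Conversely, assume (ii). For $V\in X$, we have $\Pi V\in X_h$. Taking $U_0=\Pi V$ in~\eqref{dual1} and letting $h\to0$, we get $|(e^{-TA}V,Z_T)|\le Me^{-\mu T}\|V\|\,\|Z_T\|$. The admissible $Z_T$ are dense in $X$, so (i) holds. \Fin

\subsection{The observability inequality}

In the rest of this section and in Section~\ref{s:control}, we are in the conservative case and we assume~\eqref{obs}. Let $\FF$ be the product of two copies of $L^2$ on the interior faces with $L^2(\Gamma)$, and set
$$
JU=\bigl((\zeta/2)^{1/2}[y],\ (2\zeta)^{-1/2}[q],\ \zeta^{1/2}y|_\Gamma\bigr),\qquad \iota v=(0,0,\zeta^{1/2}\rho v).
$$
Let $J^*:\FF\to V_h$ be the adjoint of the restriction of $J$ to $V_h$. Then $\|JU\|_\FF=|U|_h$ and $A_h=C_h+J^*J$, and $J^*$ takes values in $X_h$.

We will consider all the evolutions that differ from the centered scheme by a change of the fluxes:
$$
\mathcal P_h=\{(U,m)\in H^1(0,T;X_h)\times L^2(0,T;\FF):\ U'+C_hU=J^*m\}.
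$$
The upwind scheme corresponds to $m=-JU$ and the centered scheme to $m=0$. For $(U,m)\in\mathcal P_h$ with $U=(y,q)$, we define the observation
$$
\Xi(U,m)=\bigl(\rho\,q\cdot\nu+\iota^*m,\ JU,\ m\bigr)\in\mathcal H:=L^2(\Sigma_T)\times L^2(0,T;\FF)^2
$$
and the quantities
$$
D^2=\int_0^T\bigl(|U|_h^2+\|m\|_\FF^2\bigr),\qquad \mathsf U=\max_{[0,T]}\|U(t)\| .
$$

\begin{lemma}\label{l:dual}
Let $Y_0\in D(A^{p+1})$ and let $v$ be its null control of minimal norm. For all $(U,m)\in\mathcal P_h$,
$$
\bigl|(U(0),Y_0)+\langle\Xi(U,m),(v,0,0)\rangle_{\mathcal H}\bigr|\le Ch^{p+1/2}\bigl(D+h^{1/2}\mathsf U\bigr)\|(1+A)^{p+1}Y_0\| .
$$
\end{lemma}

\Proof Let $Y$ be given by Proposition~\ref{p:reg} and let $E=Y-\Pi Y$. We have $Y_t=L^*Y$ and $JY=\iota v$. Testing the equation of $U$ with $\Pi Y$ and using~\eqref{cons3}, we get
$$
\frac{d}{dt}(U,Y)=\int_\Gamma\rho v\,q\cdot\nu+(m,\iota v)_\FF+c_h(U,E)-(m,JE)_\FF .
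$$
Integrate over $(0,T)$ and bound the last two terms by~\eqref{cons1}. Since $U(T)\perp\NN_h$ and $Y(T)\in\NN$, \eqref{kernel} gives $|(U(T),Y(T))|\le Ch^{p+1}\mathsf U\,\|Y(T)\|_{H^{p+1}}$. \Fin

\begin{theorem}\label{th:obs}
Assume~\eqref{obs}. There exist $h_0,C>0$ such that, for every mesh of size $h\le h_0$ and every $(U,m)\in\mathcal P_h$,
\begin{equation}\label{dobs}
\max_{[0,T]}\|U(t)\|^2\le C\Bigl(\iint_{\Sigma_T}\rho^2|q\cdot\nu|^2+\int_0^T|U|_h^2+\int_0^T\|m\|_\FF^2\Bigr).
\end{equation}
In particular, the solutions of~\eqref{scheme} with $U(0)\in X_h$ satisfy
$$
\|U(0)\|^2\le C\Bigl(\iint_{\Sigma_T}\rho^2|q\cdot\nu|^2+\|U(0)\|^2-\|U(T)\|^2\Bigr).
$$
\end{theorem}

\Proof Since $\frac{d}{dt}\|U\|^2=2(m,JU)_\FF$, we have $\mathsf U\le\|U(0)\|+D$.

We first compare $U$ with a solution of the backward upwind scheme. The function $E(t)=U(t)-e^{-(T-t)A_h^*}U(T)$ satisfies $-E'+A_h^*E=J^*(JU-m)$ and $E(T)=0$. Hence
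$$
\|E(0)\|^2+2\int_0^T|E|_h^2=2\int_0^T(JU-m,JE)_\FF\le2\int_0^T|E|_h^2+D^2 .
$$
With $k=\Lambda k_h$, Proposition~\ref{p:low} now yields
\begin{equation}\label{high}
\|(1-S_k^*)U(0)\|\le C\bigl(\Lambda^{-1}+h^{\frac1{4p+4}}\bigr)\mathsf U+2D .
\end{equation}

Next, we apply Lemma~\ref{l:dual} to $Y_0=S_kW$, with $W$ an arbitrary unit vector. The associated control is bounded in $L^2(\Sigma_T)$ independently of $k$. By~\eqref{Sk} and~\eqref{kh},
\begin{equation}\label{lowpart}
\|S_k^*U(0)\|\le C\|\rho\,q\cdot\nu\|_{L^2(\Sigma_T)}+C\Lambda^{p+1}\bigl(D+h^{1/2}\mathsf U\bigr).
\end{equation}
Add~\eqref{high} and~\eqref{lowpart}. If we choose $\Lambda$ large and then $h_0$ small, the terms containing $\mathsf U$ are absorbed in the left hand side of $\mathsf U\le\|U(0)\|+D$. This proves~\eqref{dobs}. The last assertion follows from~\eqref{energy}. \Fin

\section{A variational approach to the discrete control problem}\label{s:control}

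Let $B_h:L^2(\Gamma)\to V_h$ be given by $(B_hv,V)=\int_\Gamma\rho v\,r\cdot\nu$ for $V=(z,r)$. The upwind approximation of~\eqref{wave} is
\begin{equation}\label{upw}
Y'+C_hY+J^*(JY-\iota v)=B_hv,\qquad Y(0)=\Pi Y_0 .
\end{equation}
As in the dual form of Tychonoff regularization~\cite{GLL,Z05}, we allow an auxiliary control, which will vanish in the limit. Here it is the stabilizing part of the numerical flux. Let $\mathcal C_h(Y_0)$ be the set of triples $\xi=(v,w,j)\in\mathcal H$ such that the solution of
\begin{equation}\label{ctrl}
Y'+C_hY=B_hv+J^*w,\qquad Y(0)=\Pi Y_0
\end{equation}
satisfies
$$
JY-\iota v=j\qquad\text{and}\qquad Y(T)\in\NN_h .
$$
The final condition means that the discrete system is exactly at rest: $y=0$ and $\nabla\cdot q=0$. Notice that~\eqref{ctrl} is~\eqref{upw} with the additional source $J^*(w+j)$. Following the primal approach of~\cite{CFM}, we let the state enter the cost, through its jumps $j$:
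\begin{equation}\label{min}
\text{Minimize }\ \|\xi\|_{\mathcal H}^2\quad\text{subject to }\ \xi\in\mathcal C_h(Y_0).
\end{equation}

\begin{theorem}\label{th:control}
Assume~\eqref{obs} and let $h\le h_0$. For each $Y_0\in X$, problem~\eqref{min} has exactly one solution $\xi_h=(v_h,w_h,j_h)$. It depends linearly on $Y_0$ and $\|\xi_h\|_{\mathcal H}\le C\|Y_0\|$. If $v$ is the null control of minimal norm for~\eqref{wave}, then, along any sequence of meshes with $h\to0$,
$$
e_h:=\|v_h-v\|_{L^2(\Sigma_T)}+\|w_h\|_{L^2(0,T;\FF)}+\|j_h\|_{L^2(0,T;\FF)}\to0 .
$$
If $Y_0\in D(A^{p+1})$, then $e_h\le Ch^{p+1/2}\|(1+A)^{p+1}Y_0\|$.
\end{theorem}

\Proof Let $\xi=(v,w,j)\in\mathcal H$ be arbitrary and let $Y$ solve~\eqref{ctrl}. For $(U,m)\in\mathcal P_h$, the skew-symmetry of $C_h$ gives
$$
(Y(T),U(T))-(Y_0,U(0))=\langle\xi,\Xi(U,m)\rangle_{\mathcal H}+\int_0^T(JY-\iota v-j,\,m)_\FF .
$$
Here $U(T)\in X_h$ and $m$ can be prescribed independently. Hence $\xi\in\mathcal C_h(Y_0)$ if and only if
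\begin{equation}\label{var}
\langle\xi,\Xi(U,m)\rangle_{\mathcal H}=-(Y_0,U(0))\qquad\forall(U,m)\in\mathcal P_h .
\end{equation}
By Theorem~\ref{th:obs},
\begin{equation}\label{coer}
\mathsf U+D\le C\|\Xi(U,m)\|_{\mathcal H}.
\end{equation}
So the range $\mathcal R_h$ of $\Xi$ is closed and, by Riesz's theorem, \eqref{var} has a unique solution $\xi_h\in\mathcal R_h$, with $\|\xi_h\|_{\mathcal H}\le C\|Y_0\|$. As $\mathcal C_h(0)=\mathcal R_h^\perp$, this is the unique solution of~\eqref{min}.

Now assume that $\|(1+A)^{p+1}Y_0\|=1$, let $v$ be the control of minimal norm and put $\xi_*=(v,0,0)$. From Lemma~\ref{l:dual}, \eqref{var} and~\eqref{coer}, we get
\begin{equation}\label{e1}
|\langle\xi_*-\xi_h,\xi\rangle_{\mathcal H}|\le Ch^{p+1/2}\|\xi\|_{\mathcal H}\qquad\forall\xi\in\mathcal R_h .
\end{equation}

It remains to prove the same bound for $\xi=(\bar v,\bar w,\bar j)\in\mathcal C_h(0)$. Let $\bar Y$ be the associated solution of~\eqref{ctrl}. Then $\int_0^T|\bar Y|_h^2\le C\|\xi\|_{\mathcal H}^2$, and $\max_t\|\bar Y\|\le Ch^{-1/2}\|\xi\|_{\mathcal H}$ by~\eqref{approx}. Let $\Phi=(z,r)$ be as in Proposition~\ref{p:reg}, so that $v=\rho\,r\cdot\nu$, and let $E=\Phi-\Pi\Phi$. Since $J\Phi=0$ and $c_h(\bar Y,\Phi)=(\bar Y,\Phi_t)$, we have
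$$
\frac{d}{dt}(\bar Y,\Phi)=\int_\Gamma\bar v\,v-\int_\Gamma\rho\,\bar v\,E_2\cdot\nu+c_h(\bar Y,E)-(\bar w,JE)_\FF ,
$$
where $E_2$ is the vector part of $E$. The left hand side has zero integral over $(0,T)$, because $\bar Y(0)=0$, $\bar Y(T)\in\NN$ and $\Phi(T)\in X$. By~\eqref{approx} and~\eqref{cons1}, $|\langle\xi_*,\xi\rangle_{\mathcal H}|\le Ch^{p+1/2}\|\xi\|_{\mathcal H}$. As $\xi_h\perp\xi$, \eqref{e1} also holds on $\mathcal R_h^\perp$.

This proves the error estimate. The convergence for all $Y_0\in X$ follows from the density of $D(A^{p+1})$ and the uniform boundedness of the linear maps $Y_0\mapsto\xi_h$. \Fin

\begin{remark}{\rm
Suppose that only $v_h$ is applied, in the plain upwind scheme~\eqref{upw}. The difference with the solution of~\eqref{ctrl} solves $E'+A_hE=J^*(w_h+j_h)$ with $E(0)=0$. By the energy identity, the final state is at a distance at most $e_h$ from $\NN_h$. \Fin}
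\end{remark}

\section{Conforming elements: an explicit obstruction}\label{s:trap}

We now take $\Omega=(0,1)^d$ and $a$ equal to the identity, and we use continuous multilinear elements on product meshes. For $d=1$, these are the usual $P_1$ elements. Let $\Delta_h$ be the Galerkin Dirichlet Laplacian and consider
\begin{equation}\label{fem}
u_{tt}-\Delta_hu=0,\qquad \mathcal E(u)=\|u_t\|_{L^2}^2+\|\nabla u\|_{L^2}^2 .
\end{equation}
We fix $\delta\in(0,1/2)$ and observe on the large set $\omega=\{x\in\Omega:\max_i|x_i-\frac12|>\delta\}$. We write $f\asymp g$ when $f/g$ lies between two positive constants.

The mesh constructed below acts like the quarter-wave stack of optics. Trapping by oscillating coefficients is well known for the continuous equation, see~\cite{CZ}. Here the coefficients are constant and the oscillation comes from the discretization error.

\begin{theorem}\label{th:trap}
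For all integers $n,m\ge1$, there is a product mesh whose edges take two lengths, in a ratio at most $3$, the larger one being $h\asymp1/(mn)$, with the following property. There is an eigenfunction $\Psi$ of $-\Delta_h$, with eigenvalue $\varpi^2$, such that $\varpi\asymp n$ and
$$
\int_\omega\Psi^2\le Ce^{-c\gamma}\int_\Omega\Psi^2,\qquad \int_\Gamma|\partial_\nu\Psi|^2\le Ce^{-c\gamma}\int_\Omega|\nabla\Psi|^2,\qquad \gamma:=\frac{n}{m^2}\asymp\varpi^3h^2 .
$$
The constants $c,C>0$ depend only on $d$ and $\delta$.
\end{theorem}

\Proof Let $d=1$ and $k>0$. For a linear function with end values $u_0,u_1$ on a cell of length $\varepsilon/k$, define
$$
s_0=\frac{u_1-u_0}{\varepsilon}+\frac\varepsilon6(2u_0+u_1),\qquad s_1=\frac{u_1-u_0}{\varepsilon}-\frac\varepsilon6(u_0+2u_1).
$$
The Galerkin equation $-\Delta_hu=k^2u$ at an interior node says that the value $s_1$ of the cell on the left equals the value $s_0$ of the cell on the right. With $Z=(1-\varepsilon^2/12)^{1/2}$ and $\tau=\varepsilon/(2Z)$, the definitions are equivalent to
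$$
Z(u_1-u_0)=\tau(s_0+s_1),\qquad s_1-s_0=-\tau Z(u_0+u_1).
$$
In other words, crossing the cell multiplies $s+iZu$ by $(1+i\tau)/(1-i\tau)=e^{2i\arctan\tau}$.

For an integer $l\ge1$, set
$$
\tau_l=\tan\frac{\pi}{4l},\qquad Z_l=(1+\tau_l^2/3)^{-1/2},\qquad \varepsilon_l=2\tau_lZ_l .
$$
Then $\varepsilon=\varepsilon_l$ gives $Z=Z_l$ and $\tau=\tau_l$. Thus a block of $l$ cells of length $\varepsilon_l/k$ multiplies $s+iZ_lu$ exactly by $i$. We call \emph{period} a block with $l=m$ followed by a block with $l=2m$. Along a period, the pair $(u,s)$ evolves as
$$
(0,1)\ \longmapsto\ (1/Z_m,0)\ \longmapsto\ (0,-\lambda),\qquad \lambda=\frac{Z_{2m}}{Z_m},\qquad \log\lambda\asymp m^{-2}.
$$
Take $k=2nm(\varepsilon_m+2\varepsilon_{2m})\asymp n$. Then $n$ periods fill $[0,1/2]$ exactly, $h=\varepsilon_m/k\asymp1/(mn)$, and $1\le\varepsilon_m/\varepsilon_{2m}\le3$. The solution $\phi$ that starts from $(u,s)=(0,1)$ vanishes at $x=1/2$. If we reflect the mesh about this point and extend $\phi$ as an odd function, we get an eigenfunction with eigenvalue $k^2$.

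On the period number $j$, $0\le j<n$, we have $\int\phi^2\asymp\lambda^{2j}/n$. Comparing geometric sums,
$$
\int_{|x-1/2|>\delta}\phi^2\le C\lambda^{-4\delta n}\int_0^1\phi^2,\qquad \int_0^1\phi^2\ge c\lambda^{n}.
$$
Also, $|\phi'(0)|=|\phi'(1)|\le Ck$ and $\int_0^1\phi'^2=k^2\int_0^1\phi^2$. This proves the theorem for $d=1$. In dimension $d$, take the product mesh and $\Psi=\phi(x_1)\cdots\phi(x_d)$, for which $\varpi^2=dk^2$. \Fin

\begin{corollary}\label{cor:fail}
Let $T>0$ be arbitrary. On product meshes whose edge lengths are in a ratio at most $3$, the following holds.
\begin{enumerate}
\item[(a)] \emph{Filtering.} If $K(h)\,h^{2/3}\to\infty$, neither of the inequalities
\begin{equation}\label{femobs}
\mathcal E(u)\le C\int_0^T\!\!\int_\omega u_t^2,\qquad \mathcal E(u)\le C\iint_{\Sigma_T}|\partial_\nu u|^2
\end{equation}
is uniform for the solutions of~\eqref{fem} with frequencies at most $K(h)$. For $K(h)=\varepsilon/h$, with any $\varepsilon>0$, the constants grow at least like $e^{c/h}$ along a sequence of meshes.
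\item[(b)] \emph{Two grids.} For any fixed integer $\ell$, the first inequality in~\eqref{femobs} is not uniform for data in a coarse finite element space, even if the fine mesh is obtained by dividing each coarse edge into $\ell$ equal parts.
\item[(c)] \emph{Tychonoff regularization.} Neither inequality becomes uniform for all the solutions of~\eqref{fem} if $Ch^2\iint_{Q_T}|\nabla u_t|^2$ is added to the right hand side.
\item[(d)] \emph{Viscosity.} The Galerkin approximation of $u_{tt}-\Delta u+1_\omega u_t-h^2\Delta u_t=0$ is not uniformly exponentially stable.
\end{enumerate}
\end{corollary}

\Proof Let $u=\Psi\cos\varpi t$, normalized by $\mathcal E(u)=1$. Both integrals in~\eqref{femobs} are $O(Te^{-c\gamma})$. To get (a), take $n=\Lambda m^2$, let $m\to\infty$ and then $\Lambda\to\infty$; note that $\varpi\asymp\Lambda^{1/3}h^{-2/3}$. For $K(h)=\varepsilon/h$, fix $m$ large and let $n\to\infty$.

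For the other assertions, take $n=m^3$ and $m\to\infty$, so that $\gamma=m$ and $\varpi h\asymp1/m$. The additional term in (c) is $O(T/m^2)$. In (b), take $m$ a multiple of $\ell$ and merge the cells of each block in groups of $\ell$. On the period number $j$, consecutive slopes of $\phi$ differ by $O(k\lambda^j/m)$. Hence the coarse interpolant of $\Psi$ differs from $\Psi$ by $O(\ell/m)$ in the energy norm. The same is true at all times for the corresponding solutions, whose observation therefore tends to zero. In (d), $u$ solves the damped equation with a source of size $O(e^{-cm}+m^{-2})$ in $L^2(\Omega)$. So, on any fixed time interval, the energy of the damped solution with the same data tends to $1$. \Fin

\begin{remark}{\rm
The exponent $2/3$ is exact, in view of the positive result of~\cite{Miller}. We recall why. Let $u$ solve~\eqref{fem} with frequencies at most $K$, and let $w=\Delta^{-1}\Delta_hu$, where $\Delta^{-1}$ is the inverse Dirichlet Laplacian. Then $\|\nabla w\|_{L^2}\ge\|\nabla u\|_{L^2}$, and the usual $L^2$ error estimate gives
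$$
\|w_t-u_t\|_{L^2}\le Ch^2K^2\mathcal E(u)^{1/2},\qquad \|w_{tt}-\Delta w\|_{L^2}=\|w_{tt}-u_{tt}\|_{L^2}\le Ch^2K^3\mathcal E(u)^{1/2}.
$$
If $K^3h^2$ is small, continuous observability from $\omega$, applied to $w$, implies the first inequality in~\eqref{femobs}. \Fin}
\end{remark}

\section{Further comments and concluding remarks}\label{s:end}

\subsection{Conservative versus dissipative schemes}

Sections~\ref{s:main} and~\ref{s:trap} can be summarized as follows. On an irregular mesh, the discretization error scatters the waves, and it can trap them at frequencies well below $1/h$. The classical remedies act only near $1/h$, which is too late. In the upwind scheme, the error is itself controlled by the dissipation, and the dissipation takes over precisely at the frequency where the error becomes significant. When $d=1$, Theorems~\ref{th:stab} and~\ref{th:obs} apply to the very meshes of Theorem~\ref{th:trap}.

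\subsection{Using the boundary control alone}

Theorem~\ref{th:obs} also has a consequence in which no auxiliary control appears. Let $\Phi=(z,r)$ solve $-\Phi'+A_h^*\Phi=0$ in $X_h$, and let $O=\rho(r\cdot\nu+\zeta z)$ be the observation dual to the control in~\eqref{upw}. From~\eqref{dobs} with $m=J\Phi$ and the energy identity,
$$
\|\Phi(0)\|^2\le\|O\|_{L^2(\Sigma_T)}^2+\vartheta\|\Phi(T)\|^2,
$$
with $\vartheta\in(0,1)$ independent of the mesh. By Riesz's theorem, for every discrete initial state there is $v$ such that the solution of~\eqref{upw} satisfies
$$
\|v\|_{L^2(\Sigma_T)}^2+\vartheta^{-1}\dist(Y(T),\NN_h)^2\le\dist(Y(0),\NN_h)^2 .
$$
By iteration, the upwind scheme can be brought to rest at a uniform exponential rate, with Dirichlet controls that are uniformly bounded in $L^2(\Gamma\times(0,\infty))$.

\subsection{Time-harmonic problems and time discretization}

Assume assertion (i) of Theorem~\ref{th:stab}. Taking Laplace transforms, we get $\|(ik+A_h)^{-1}\|\le M/\mu$ on $X_h$, for all real $k$ and all $h\le h_0$. The upwind approximation of the corresponding Helmholtz problem is thus stable, with a constant independent of $k$ and $h$ and no resolution condition. Compare with the absolute stability estimates of~\cite{FX} for linear elements in star-shaped domains.

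Uniform decay also passes to the Crank--Nicolson scheme with a time step $\tau\le Ch$. Indeed, the scalar product $(U,V)_\star=(U,V)+\int_0^\infty(e^{-tA_h}U,e^{-tA_h}V)\,dt$ is uniformly equivalent to the original one on $X_h$, and $(A_hU,U)_\star\ge\frac12\|U\|^2$. With $\bar U=\frac12(U^n+U^{n+1})$, this gives $\|U^{n+1}\|_\star^2-\|U^n\|_\star^2\le-\tau\|\bar U\|^2$. Finally, $\|U^n\|=\|(1+\frac\tau2A_h)\bar U\|\le C\|\bar U\|$.

\subsection{Extensions}

We have not proved that~\eqref{upw} can be driven exactly to rest, with uniform cost, by $v$ alone. Quasi-uniformity is used in an essential way, since a single frequency $k_h$ must serve for the whole mesh; strongly graded meshes remain open. We have also left aside time-dependent potentials, such as those in~\cite{CFM}.

Apart from Lemma~\ref{l:inv} and~\eqref{kernel}, the proofs use only the form~\eqref{Lhat} of the operator and the regularity of the continuous problem. It is natural to try the same method for Maxwell's equations and for elasticity.

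\appendix
\section{Appendix: On the proof of Proposition \ref{p:reg}}

We follow the method of~\cite{EZ10}. For $f\in C_c^\infty(\R)$, define an operator $G_f$ on $X$ by
$$
(G_f\Phi_0,\tilde\Phi_0)=\int_\R f(t)\int_\Gamma\chi^2\,(r\cdot\nu)(\tilde r\cdot\nu)\,dt,\qquad (z,r)=e^{-tA}\Phi_0,\quad(\tilde z,\tilde r)=e^{-tA}\tilde\Phi_0 .
$$
By the hidden regularity of the normal derivative~\cite{Lions}, $G_f$ is bounded, with norm at most $C\|f\|_\infty$ for $f$ supported in a fixed interval. By~\eqref{obs}, $G=G_{\eta^2}$ is invertible. The Hilbert Uniqueness Method~\cite{Lions} shows that the control of minimal norm is $v=\rho\,r\cdot\nu$, with $\Phi_0=-G^{-1}Y_0$. This proves the first assertion.

The operator $G(\tau)=e^{\tau A}Ge^{-\tau A}=G_{\eta^2(\cdot-\tau)}$ is invertible and is a smooth function of $\tau$ in the operator norm. If $Y_0\in D(A^s)$, then $e^{\tau A}\Phi_0=-G(\tau)^{-1}e^{\tau A}Y_0$ is of class $C^s$ in $\tau$. Hence $\Phi_0\in D(A^s)$, and $\partial_t^j\Phi\in C^0([0,T];H^{s-j})$ for $j\le s$. Here and below, all the norms are bounded by $C\|(1+A)^sY_0\|$.

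Set $g=\rho v=\chi^2\eta^2\,r\cdot\nu$ and $g_1(t)=\int_0^tg$. By hidden regularity, $\partial_t^jg\in L^2(\Sigma_T)$ for $j\le s$. We also have
\begin{equation}\label{g1}
\partial_t^jg_1\in C^0([0,T];H^{s-j+1/2}(\Gamma)),\qquad 0\le j\le s .
\end{equation}
For $j\ge1$, this is the trace theorem. For $j=0$, it follows from the identity
$$
\int_0^t\eta^2\Phi=A^{-1}\Bigl(\int_0^t(\eta^2)'\Phi-\eta(t)^2\Phi(t)\Bigr),
$$
whose right hand side is continuous with values in $D(A^{s+1})$.

Let $y$ be the solution of~\eqref{wave}. Since $g$ vanishes near $t=0$ and $Y_0\in D(A^s)$, we may differentiate the problem $s$ times with respect to $t$. This gives $\partial_t^jy\in C^0([0,T];L^2)\cap C^1([0,T];H^{-1})$ for $j\le s$. The function $\psi=\psi_0+\int_0^ty$ satisfies
$$
\nabla\cdot(a\nabla\partial_t^j\psi)=\partial_t^{j+2}\psi\ \text{ in }\Omega,\qquad \partial_t^j\psi=\partial_t^jg_1\ \text{ on }\Gamma .
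$$
Using~\eqref{g1} and elliptic regularity for $j=s,s-1,\dots,0$, we obtain $\partial_t^j\psi\in C^0([0,T];H^{s+1-j})$. Thus $Y=(\psi_t,a\nabla\psi)$ has the stated regularity and solves the first order system. Finally, $y(\cdot,T)=0$ and $\nabla\cdot(a\nabla\psi)(\cdot,T)=y_t(\cdot,T)=0$, that is, $Y(T)\in\NN$. \Fin

\end{document}
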